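\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propn}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand\bbc{\mathbb{C}}
\newcommand\bbr{\mathbb{R}}
\newcommand\bbz{\mathbb{Z}}
\newcommand\bbe{\mathbb{E}}
\newcommand\mca{\mathcal{A}}
\newcommand\mce{\mathcal{E}}
\newcommand\mcp{\mathcal{P}}
\newcommand\dist{\operatorname{dist}}

\begin{document}
\title[von Neumann algebras of generic groups]{The von Neumann algebra of a generic group with few relators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we decide when a random group with $n$ generators and $m$ long relators has a free group factor as its von Neumann algebra. With probability tending to one, the algebra is isomorphic to $L(F_2)$ if $m\le n-2$, and is not an interpolated free group factor if $m\ge n-1$. The isomorphism holds under an explicit small cancellation condition, which also covers quotients of free groups by high powers of finitely many words.
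\end{abstract}
\maketitle

\section{Introduction}

It is an old problem to determine which groups $\Gamma$ have a free group factor as their von Neumann algebra; de la Harpe and Voiculescu posed it for Fuchsian groups in \cite{HV}. Amalgams over finite subgroups can be treated by the results of Dykema and Redelmeier \cite{DR}, and Shlyakhtenko \cite{Sh2} has recently treated surface groups and some other amalgams over $\bbz$. In this paper we solve the problem for generic presentations. Fix $n\ge2$ and $m\ge1$, and let $\Gamma$ have $n$ generators and $m$ random cyclically reduced relators of length $L$. Theorem \ref{random} says that, with probability tending to one as $L\to\infty$,
\[
L(\Gamma)\cong L(F_2)\quad\text{if and only if}\quad m\le n-2.
\]
To our knowledge the isomorphism was not known for any pair $(n,m)$. We deduce it from a deterministic criterion, Theorem \ref{main}, which requires no splitting of $\Gamma$.

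Two weaker conclusions have been proposed for groups with positive first $\ell^2$-Betti number: that $L(\Gamma)$ is not strongly $1$-bounded \cite[Conjecture 3.6(a)]{Sh1}, and that it has a finite index subalgebra which is a free product \cite[Problem 1.2]{Cetal}. For generic presentations both follow. The ``only if'' half of the theorem reduces by \cite{Sh1} to the vanishing of that Betti number. This was proved for $n=2$ and conjectured in general in \cite{KKW}, and the Betti number is also the subject of \cite{DS}. We include a short proof of the vanishing and claim no priority for it.

The plan resembles that of \cite{DR}. There an unknown algebra is reached from a known one through \emph{simple steps}, each of which makes one elementary change and is understood by splitting off a free factor. Our simple step loosens the relation on one face of the Cayley complex. The main work is to perform these steps on all faces at once, which carries a stabilization of $L(\Gamma)$ to $L(F_n)$.

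Several ideas are borrowed. Attaching free variables to lassos is the construction of the planar master field \cite{AS,Le}, used on universal covers of surfaces in \cite{DL}. Our cuts are variants of Wise's walls \cite{Wi}, and branching walls were used to build $\ell^p$-cocycles in \cite{BK}. Exponentiating trace preserving vector fields goes back to Voiculescu \cite{Vo}. Vector fields made from a cocycle and the conjugates of a free variable come from OpenAI's proof that the free group factors are isomorphic \cite{OAI}. We remove the stabilization by adapting that proof, in the form given to it in \cite{Sh3}.

\section{Basic Facts and Definitions}

Every von Neumann algebra carries a faithful normal tracial state $\tau$, which isomorphisms preserve. We write $L^2_0(M)=L^2(M)\ominus\bbc$, and $P^{u}$ for the compression of a II$_1$ factor $P$ by a projection of trace $u$. The constant $C$ may change from line to line. We use the following results.
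\begin{enumerate}
\item[(F1)] The interpolated free group factors are closed under compressions and under free products with $L(\bbz)$ \cite{Dy,Ra}. They are all isomorphic to $L(F_2)$ \cite{OAI,Sh3}.
\item[(F2)] For a II$_1$ factor $P$ and an integer $k\geq1$ we have $(P*L(\bbz))^{1/k}\cong P^{1/k}*L(F_{k^2})$ \cite{DyR}.
\item[(F3)] Let $D\subseteq P$ be abelian with minimal projections $q_1,\dots,q_k$ adding to $1$, and set
\[
P_j=P*_D\bigl(L(\bbz)q_1\oplus\dots\oplus L(\bbz)q_j\oplus\bbc q_{j+1}\oplus\dots\oplus\bbc q_k\bigr).
\]
Then $q_jP_jq_j\cong q_jP_{j-1}q_j*L(\bbz)$ \cite[Lemma 3.3]{DR}.
\item[(F4)] Let $N\subseteq M$ have separable preduals. If automorphisms $\beta_j$ of $M$ satisfy $\|\beta_j(x)-x\|_2\to0$ for all $x\in N$ and $\dist_2(y,\beta_j(N))\to0$ for all $y\in M$, then $N\cong M$ \cite[Proposition 1.1]{Sh3}.
\end{enumerate}

Let $\Gamma=\langle a_1,\dots,a_n\mid r_1,\dots,r_m\rangle=F/R$, where $F$ is free on the $a_j$. The $r_i$ are cyclically reduced, and none is conjugate to another or to the inverse of another. Let $k_i$ be the largest integer such that $r_i$ is a $k_i$th power. Form $X$ from the Cayley graph by attaching one regular polygon, called a \emph{face}, along each cycle labelled by a relator. The label orients the face. We write $|f|$ for the perimeter of a face, and $|f\cap f'|$ for the number of edges common to two faces.

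The condition $C'(\lambda)$ says that a path on the boundaries of two different faces $f,f'$ is shorter than $\lambda|f|$. For $\lambda\le1/6$ the following facts are standard \cite[Chapter V]{LS}, \cite{Wi}. Faces are embedded, two faces have connected or empty intersection, and $X$ is contractible. A face labelled $r_i$ has cyclic stabilizer of order $k_i$. Finally there is Greendlinger's lemma: every nontrivial reduced closed path in the Cayley graph, wherever it is based, has a subpath of length greater than $(1-3\lambda)|f|$ on the boundary of some face $f$.

\begin{defn}
Set
\[
\kappa=\max_f\sum_{f'\ne f}\frac{|f\cap f'|^2}{|f|\,|f'|}.
\]
The presentation is \emph{sparse} if $\sum_i1/k_i<n-1$ and there are $\lambda<1/22$ and $0<\rho<1$ such that $C'(\lambda)$ holds, $\lambda|r_i|\ge1$ for all $i$, and $\kappa\le(1-22\lambda)^2\rho^2$.
\end{defn}

Call the centre of a face its \emph{puncture}. Let $X^\circ$ be $X$ without the punctures and let $v$ be the identity vertex. Since $X^\circ$ deformation retracts onto the Cayley graph, the elements of $F$ are the homotopy classes of paths in $X^\circ$ from $v$ to a vertex, and $R=\pi_1(X^\circ,v)$. A \emph{tail} is a path from $v$ to a puncture which otherwise lies in $X^\circ$. Following a tail, going once positively round the puncture and returning gives a \emph{lasso}. The lassos are the conjugates in $F$ of the $r_i$, and those round a given face form one conjugacy class of $R$. A \emph{lasso basis} is a free basis of $R$ consisting of one lasso for each face.

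\begin{defn}
Let $\mcp=\bbc F*\bbc\langle s_1,\dots,s_l\rangle$, with the $s_i$ self-adjoint. The \emph{degree} of a monomial is the element of $\Gamma$ obtained by deleting the $s_i$. A polynomial is \emph{homogeneous} if its monomials have the same degree, and \emph{neutral} if that degree is $1$. Its \emph{length} is the largest length of its monomials in the letters $a_j^{\pm1},s_i$.

A \emph{model} is a unital $*$-homomorphism $\pi:\mcp\to M$ with weakly dense range such that $\tau\circ\pi$ vanishes on the monomials which are not neutral. A family of models has \emph{rapid decay} if there are $C,d$ such that $\|\pi(P)\|\le C(1+\ell)^d\|\pi(P)\|_2$ for every $\pi$ in the family and every homogeneous $P$ of length at most $\ell$.
\end{defn}

\section{Preparatory Lemmas}

In this section the presentation satisfies $C'(\lambda)$, with $\lambda<1/22$ and $\lambda|r_i|\ge1$. The existence of lasso bases goes back to Cohen and Lyndon \cite{CL}. We need a quantitative form.

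\begin{lemma}\label{basis}
There is a lasso basis $(c_f)$ such that every element of $R$ of length $\ell$ in $F$ has length at most $\ell(\ell+1)$ in the $c_f$.
\end{lemma}
\begin{proof}
Take a spanning tree of the Cayley graph consisting of geodesics from $v$. The loops $\beta_e$ determined by the edges $e$ outside the tree form a basis of $R$. By Greendlinger's lemma, $\beta_e$ has a subpath of length greater than $(1-3\lambda)|f_e|$ on some face $f_e$. A geodesic covers at most half of a face. So this subpath consists of $e$ and, on each side of $e$, more than $(\frac12-4\lambda)|f_e|$ tree edges descending towards $v$. The remaining arc $A_e$ of $\partial f_e$ is shorter than $3\lambda|f_e|$, so it is strictly closer to $v$ than $e$ is. Thus $e$ is the unique farthest non-tree edge of $f_e$, and $e\mapsto f_e$ is injective.

We claim that $A_e$ contains at most one non-tree edge. Otherwise two such edges $e',e''$ are joined in $A_e$ by a tree path, which descends from $e'$ to a vertex $z$ and then ascends to $e''$. The tree path from $e'$ towards $v$ begins with more than $(\frac12-4\lambda)|f_{e'}|$ edges of $f_{e'}$, and $f_{e'}\ne f_e$. Hence the descent is shorter than $\lambda|f_{e'}|$. The same holds for $e''$. Then the tree path from $z$ towards $v$ follows both $f_{e'}$ and $f_{e''}$ for more than $(\frac12-5\lambda)\min(|f_{e'}|,|f_{e''}|)$ edges, contradicting $C'(\lambda)$.

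So, up to inversion, a lasso round $f_e$ is $\beta_e$ or $\beta_e\beta_{e'}^{\pm1}$, with $e'$ closer to $v$ than $e$. By induction on distance these lassos form a basis, in which $\beta_e$ has length at most $\dist(v,e)+1$. This gives the bound. The faces $f_e$ already make the Cayley graph simply connected, so any further face would give $H_2(X)\ne0$. Thus every face is an $f_e$.
\end{proof}

Fix this basis. Let $Q$ be generated by free self-adjoint elements $s_f$, one for each face, each uniformly distributed on $[-\pi,\pi]$. For a family of real numbers $t=(t_f)$ define a unitary representation of $R$ by $\pi_t(c_f)=\exp(it_fs_f)$. For a lasso $c=gc_fg^{-1}$, with $g\in R$, set
\[
s_t(c)=\pi_t(g)s_f\pi_t(g)^*.
\]
This is well defined, because $c_f$ generates its centralizer in $R$. Note that $\pi_t(c)=\exp(it_fs_t(c))$.

\begin{lemma}\label{free}
(a) For every lasso basis $(c'_f)$, the elements $s_t(c_f')$ are free and generate $Q$.

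(b) Suppose that $R=R_1*\dots*R_k$ and every lasso is conjugate in $R$ into some $R_j$. Then there is a lasso basis which is a union of bases of the $R_j$. The algebras $Q(R_j)$ generated by the $s_t(c)$, for lassos $c\in R_j$, are free and generate $Q$.
\end{lemma}
\begin{proof}
(a) The algebra generated contains $\pi_t(R)$, and hence every $s_f$. Given a finite set $K$ of faces, choose a finite set $K'\supseteq K$ such that $c'_f\in R'=\langle c_h:h\in K'\rangle$ for $f\in K$. The retraction $R\to R'$ killing the other $c_h$ takes $(c'_f)_{f\in K'}$ to a generating set of $R'$, hence to a basis. This basis consists of conjugates of the $c_f$ and contains $(c_f')_{f\in K}$. By \cite{Mc} it is obtained from $(c_f)_{f\in K'}$ by finitely many moves, each conjugating one basis element by another or its inverse. Such a move conjugates one member of a free family by a unitary function of another, and so preserves freeness.

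(b) Choose for each face a lasso $d_f$ lying in some $R_j$, and let $Z_j$ be the set of faces with $d_f\in R_j$. The $d_f$ normally generate $R$, so those with $f\in Z_j$ normally generate $R_j$. Hence the kernel of the retraction $p_j:R\to R_j$ is the normal closure of $\{c_f:f\notin Z_j\}$, and $(p_j(c_f))_{f\in Z_j}$ is a basis of $R_j$. Every lasso in $R_j$ round $f$ is conjugate in $R_j$ to $p_j(c_f)$. In particular $p_j(c_f)$ is a lasso, and the elements $s_t(p_j(c_f))$, $f\in Z_j$, generate $Q(R_j)$. Now apply (a).
\end{proof}

Let $t$ be a real number, regarded as a constant family. For $g\in F$ the elements $gc_fg^{-1}$ form a lasso basis. By Lemma \ref{free} there is an automorphism $\alpha_g$ of $Q$ with $\alpha_g(s_f)=s_t(gc_fg^{-1})$. It takes $\pi_t(h)$ to $\pi_t(ghg^{-1})$ for $h\in R$, and so takes $s_t(c)$ to $s_t(gcg^{-1})$. Thus $\alpha$ is an action of $F$, implemented on $R$ by $\pi_t$.

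A section of $F\to\Gamma$ turns $\alpha$ into a cocycle action of $\Gamma$. Let $M_t$ be the crossed product. It is generated by $Q$ and a representation $\pi_t$ of $F$ which extends the one above and implements $\alpha$, and $\tau(Q\pi_t(g))=0$ for $g\notin R$. Setting $\pi_t(s_i)=s_t(r_i)$ gives a model $\pi_t:\mcp\to M_t$.

When $t=1$, the element $\exp(is_f)$ is a Haar unitary generating $W^*(s_f)$. When $t=0$, the action just permutes the $s_f$. Therefore
\begin{equation}\label{ends}
M_1=L(F),\qquad M_0=Q\rtimes\Gamma .
\end{equation}

\begin{lemma}\label{RD}
The models $\pi_t$, $t\in\bbr$, have rapid decay.
\end{lemma}
\begin{proof}
We first recall a form of the inequalities of \cite{Ha,RX}. In a free product of algebras $B_f$, let $E_f\subseteq B_f$ be spaces of traceless elements on which $\|b\|\le K\|b\|_2$, with $K\ge1$. If $x$ is a combination of reduced words of length $p$ with letters in the $E_f$, then
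\begin{equation}\label{khin}
\|x\|\le(2p+1)K\|x\|_2.
\end{equation}
Indeed, on the free product Hilbert space each letter is the sum of a creation operator, an annihilation operator, and a diagonal operator acting on the first letter. A reduced word is then a sum of $2p+1$ products, each consisting of creations, at most one diagonal operator, and annihilations, in that order. In orthonormal bases of the $E_f$, each of the resulting parts of $x$ has the form $\sum_{I,J}V_Iz_{IJ}W_J^*$. Here the $V_I$ are partial isometries with orthogonal ranges, as are the $W_J$, and $z_{IJ}$ is a scalar or a direct sum of diagonal operators. The norm of this part is at most $(\sum\|z_{IJ}\|^2)^{1/2}\le K\|x\|_2$.

Now let $P$ be homogeneous of length at most $\ell$. Multiplying by a word of length at most $\ell$, we may assume that $P$ is neutral. Each of its monomials is sent to a product of $O(\ell)$ elements $s_t(c)$ and one $\pi_t(g)$, where $c,g\in R$ have length $O(\ell)$ in $F$. By Lemma \ref{basis}, this is a product of at most $p=O(\ell^3)$ of the elements $s_f$ and $\exp(\pm its_f)$. So $\pi_t(P)$ is a combination of reduced words of length at most $p$, with letters in the spans of
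\[
s_f^j\exp(ikts_f),\qquad 0\le j\le p,\quad |k|\le p.
\]
On an interval with normalized Lebesgue measure, a combination $b$ of $q$ exponentials with purely imaginary exponents satisfies $\|b\|\le\frac{\pi}2q\|b\|_2$ \cite[Theorem 2.3]{Er}. Our letters are uniform limits of such combinations with $q=(p+1)(2p+1)$, since $s=\lim_{\eta\to0}(e^{i\eta s}-1)/(i\eta)$. Now sum \eqref{khin} over the word lengths.
\end{proof}

\begin{lemma}\label{chain}
Let $f_0,\dots,f_k$ be faces, $k\ge1$, with $f_{j-1}\ne f_j$, and let $x_j\in f_{j-1}\cap f_j$. Suppose that for $0<j<k$ the distance from $x_j$ to $x_{j+1}$ along $\partial f_j$ is at least $5\lambda|f_j|$, with at most one exception $j$, at which $f_{j-1}\ne f_{j+1}$. Then $f_0\ne f_k$.
\end{lemma}
\begin{proof}
In a shortest counterexample the faces $f_0,\dots,f_{k-1}$ are distinct, and some index $0<j<k$ is not exceptional. Let $p_j$ be a shortest arc of $\partial f_j$ from $x_j$ to $x_{j+1}$, and let $p_0$ be a shortest arc of $\partial f_0$ from $x_k$ to $x_1$. Reduce the path $p_1\cdots p_{k-1}$. A non-exceptional $p_j$ loses less than $\lambda|f_j|$ at each end, or less than $2\lambda|f_j|$ at an end next to the exceptional arc. So the reduced path is $q_1\cdots q_{k-1}$, where $q_j\subseteq p_j$, and $|q_j|>2\lambda|f_j|$ unless $j$ is exceptional. Such a $q_j$ lies on no face but $f_j$. In particular $q_1\cdots q_{k-1}p_0$ reduces to a nontrivial closed path.

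Consider a subpath of this closed path on the boundary of a face $g$. At most one of the arcs it meets belongs to $g$, and that arc contributes at most $|g|/2$. It meets at most four other arcs: the first and last $q_j$ on it, the exceptional one, and $p_0$. Each of these contributes less than $\lambda|g|$. Since $\frac12+4\lambda<1-3\lambda$, this contradicts Greendlinger's lemma.
\end{proof}

\begin{defn}
A \emph{chord} of $f$ is a straight segment which misses the puncture and joins two non-vertex points of $\partial f$ at distance at least $5\lambda|f|$ along $\partial f$. A \emph{root} is a segment from a puncture to the midpoint of an edge of its face.

Start with one chord or root. Whenever a segment reaches a new point of an edge, continue from that point with one chord in each of the other faces containing the edge. The union of all the segments is a \emph{cut} if we started with a chord, and a \emph{slit at $f$} if we started with a root of $f$.
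\end{defn}

By Lemma \ref{chain} no face is used twice. So cuts and slits are closed embedded trees, and have product neighbourhoods away from the puncture.

Let $\mcp_0$ be the algebra generated by $R$ and symbols $s(c)$, one for each lasso, subject to $gs(c)g^{-1}=s(gcg^{-1})$. For every family $t$, we extend $\pi_t$ to $\mcp_0$ by $s(c)\mapsto s_t(c)$. Let $\Lambda$ be a slit at $f$, co-oriented so that a small positive loop round the puncture crosses it positively. For a path $p$ starting at $v$ and transverse to $\Lambda$, put
\[
D_\Lambda(p)=\sum_x\pm s(c_x).
\]
The sum is over the crossings $x$, with their signs, and $c_x$ is the lasso whose tail follows $p$ to $x$ and then follows $\Lambda$ to the puncture. This counts intersections with the lifts of $\Lambda$ to the universal cover of $X^\circ$, so it is a homotopy invariant. For $g\in R$ we have $D_\Lambda(gp)=D_\Lambda(g)+gD_\Lambda(p)g^{-1}$. Hence
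\[
\delta_\Lambda(g)=iD_\Lambda(g)g,\qquad \delta_\Lambda(s(c))=i[D_\Lambda(\theta),s(c)]
\]
defines a derivation of $\mcp_0$. Here $\theta$ is a tail of $c$; another choice changes $D_\Lambda(\theta)$ by a multiple of $s(c)$. The next lemma describes a simple step.

\begin{lemma}\label{step}
For every slit $\Lambda$ at $f$ and every $P\in\mcp_0$,
\[
\frac{\partial}{\partial t_f}\tau(\pi_t(P))=\tau(\pi_t(\delta_\Lambda P)).
\]
\end{lemma}
\begin{proof}
The space $X^\circ\setminus\Lambda$ is connected, since the two sides of $\Lambda$ are joined round the puncture. By van Kampen's theorem $R=R'*\langle c'_f\rangle$, where $R'=\pi_1(X^\circ\setminus\Lambda,v)$ and $c_f'$ is a lasso round $f$ whose tail does not cross $\Lambda$. Every other face has a lasso in $R'$ whose tail misses $\Lambda$, and its other lassos in $R'$ are conjugate to this one in $R'$.

By Lemma \ref{free}(b) we can complete $c_f'$ to a lasso basis $(c_h')$ by a basis of $R'$. The $c_h'^{\pm1}$ and $s(c_h')$ generate $\mcp_0$. The derivation $\delta_\Lambda$ kills every $s(c_h')$ and every $c_h'$ with $h\ne f$, and takes $c_f'$ to $is(c_f')c_f'$. By Lemma \ref{free}(a) the joint distribution of the $s_t(c_h')$ does not depend on $t$. Since $\pi_t(c_h')=\exp(it_hs_t(c_h'))$, the formula is the Leibniz rule.
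\end{proof}

To add the simple steps over all faces, we spread each slit out at random. A \emph{link} is an oriented chord of a face $f$ joining midpoints of edges at distance greater than $10\lambda|f|$ along $\partial f$. The number $\nu(f)$ of links of $f$ starting at a given midpoint satisfies
\[
\nu(f)\ge|f|-20\lambda|f|-2\ge(1-22\lambda)|f|.
\]
Give a link $\sigma$ of $f$ the weight $p(\sigma)=1/\nu(f)$, and a root the weight $1/|f|$. A \emph{line} is a sequence $\omega=(\sigma_0,\dots,\sigma_k)$ in which $\sigma_0$ is a root or a link, and each later $\sigma_j$ is a link starting at the end of $\sigma_{j-1}$, in a different face. Let $\Lambda_f$ be the random slit at $f$ in which the root and all the links are chosen uniformly and independently. It contains a given line starting with a root of $f$ with probability $p(\sigma_0)\cdots p(\sigma_k)$.

The group $\Gamma$ acts freely on roots and links. Let $I$ be a finite set of orbit representatives, and choose paths $\ell_\sigma$ in $X^\circ$ from $v$ to the end of each $\sigma\in I$. Suppose that $\omega$ is a line with $\sigma_k\in I$ and $\sigma_0=\gamma\sigma$, where $\sigma\in I$. Let $g(\omega)\in F$ be the path which follows $\ell_{\sigma_k}$, goes back along $\sigma_k,\dots,\sigma_1$, and then goes back along $\gamma\ell_\sigma$.

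Co-orient roots as above, and links in any $\Gamma$-invariant way. Define an $I\times I$ matrix $T$ over $\bbr F$ by
\[
T_{\sigma'\sigma}=\sum_{\omega=(\gamma\sigma,\sigma')}\pm p(\sigma')g(\omega),
\]
where the sign compares the two co-orientations at the junction. The entries of $T^k$ are the corresponding sums over lines $(\sigma_0,\dots,\sigma_k)$. Elements of $\bbr F$, and matrices over it, will act on polynomials and on $M_t$ by conjugation.

\begin{lemma}\label{decay}
Suppose that $\kappa\le(1-22\lambda)^2\rho^2$. For $t\in\bbr$, $k\ge1$ and $x,y\in L^2_0(Q)$,
\[
\sum_\omega p(\sigma_1)\cdots p(\sigma_k)\,|\langle\alpha_{g(\omega)}x,y\rangle|\le Ck\rho^k\|x\|_2\|y\|_2 ,
\]
where $\omega=(\sigma_0,\dots,\sigma_k)$ runs over the lines with $\sigma_k\in I$, and $C$ is independent of $t$. In particular $T^k$ has norm at most $Ck\rho^k$ on $L^2_0(Q)^I$.
\end{lemma}
\begin{proof}
We imitate the proof of Haagerup's inequality \cite{Ha}. A cut $\Delta$ separates $X$ into two parts, because $X$ is simply connected. Choose one part as the positive side, and choose a path in $X^\circ$ from $v$ to $\Delta$. Van Kampen's theorem gives $R=R_-*R_+$, and Lemma \ref{free} gives $Q=Q(R_-)*Q(R_+)$. Let $\Pi$ be the projection of $L^2_0(Q)$ onto the closed span of the reduced words beginning in $Q(R_+)$. These projections have three properties.
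\begin{enumerate}
\item Exchanging the sides replaces $\Pi$ by $1-\Pi$.
\item Translating the cut and the path by the image of $g\in F$, and prefixing $g$ to the path, conjugates $\Pi$ by $\alpha_g$.
\item Let $\Delta,\Delta'$ be disjoint cuts with disjoint positive sides. If the path to $\Delta'$ is homotopic to the path to $\Delta$ continued through the region between them, then $\Pi\Pi'=0$.
\end{enumerate}
The first two are clear. For the third, the two cuts give $R=R_1*R_2*R_3$, and $\Pi,\Pi'$ project onto the words beginning in $Q(R_1)$ and $Q(R_3)$ respectively.

For each link $\sigma$ of a face $f$ choose, equivariantly, a cut $\Delta(\sigma)$ whose initial chord crosses $\sigma$ and has both ends at distance at least $5\lambda|f|$ from both ends of $\sigma$. Its positive side is the one into which $\sigma$ points.

Travelling along $\Delta(\sigma_j)$ to the face of $\sigma_j$, then along a line through $\sigma_j$, and then out along $\Delta(\sigma_i)$, we pass through a sequence of faces as in Lemma \ref{chain}. So $\Delta(\sigma_j)$ meets no other face of the line, and is disjoint from $\Delta(\sigma_i)$ for $i\ne j$. Next take two lines of equal length with the same first segment but different sequences of faces. Apply Lemma \ref{chain} with the last face before they diverge as the exception. It shows that the cut at the last link of either line misses the other line and the other cut. The same holds with ``first'' and ``last'' exchanged.

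Fix $\omega$. For $0<j<k$ let $\Pi_j$ be the projection of $\Delta(\sigma_j)$, reached along $g(\omega)$. Put $\Pi_0=1$ and $\Pi_k=0$. By (1) and (3) the $\Pi_j$ decrease, so $1=\sum_{j<k}(1-\Pi_{j+1})\Pi_j$ and
\begin{equation}\label{split}
|\langle\alpha_{g(\omega)}x,y\rangle|\le\sum_{j=0}^{k-1}\|\Pi_j\alpha_{g(\omega)}x\|_2\,\|(1-\Pi_{j+1})y\|_2 .
\end{equation}
The second factor depends only on $(\sigma_{j+1},\dots,\sigma_k)$. By (2), the first depends only on the orbit of $\omega'=(\sigma_0,\dots,\sigma_j)$. Translated so that $\sigma_0\in I$, it is $\|\Pi_{\omega'}x\|_2$, where $\Delta(\sigma_j)$ is now reached along $\ell_{\sigma_0}$ and $\omega'$.

Fix $\sigma_0$, and group the lines $\omega'$ by their sequence of faces $\phi=(f_0,\dots,f_j)$. There are at most $|f_j|\prod_i|f_{i-1}\cap f_i|$ lines over $\phi$. So their weights $p(\sigma_1)\cdots p(\sigma_j)$ add to a number
\[
W(\phi)\le\frac{C}{(1-22\lambda)^{j}}\prod_{i=1}^j\frac{|f_{i-1}\cap f_i|}{\sqrt{|f_{i-1}|\,|f_i|}},
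\]
and $\sum_\phi W(\phi)^2\le C\rho^{2j}$. Over each $\phi$ select a line maximizing $\|\Pi_{\omega'}x\|_2$. By (3) the selected projections are mutually orthogonal. The Cauchy--Schwarz inequality gives
\[
\sum_{\omega'}p(\sigma_1)\cdots p(\sigma_j)\|\Pi_{\omega'}x\|_2\le C\rho^j\|x\|_2 .
\]
The same argument, run backwards from $\sigma_k$, bounds the weighted sum of the second factors by $C\rho^{k-j-1}\|y\|_2$. The orbit of a line is determined by the orbits of its two parts, so summing \eqref{split} proves the lemma.
\end{proof}

Our last lemma integrates vector fields. Let $\pi_t:\mcp\to M_t$, for $t$ in an interval $J$, now be any family of models with rapid decay and with the $\|\pi_t(s_i)\|$ bounded. Assume that for some $\rho<1$,
\begin{equation}\label{contract}
\|\pi_t(T^kP)\|_2\le Ck\rho^k\|\pi_t(P)\|_2\qquad(k\geq1)
\end{equation}
for all $t$ and all columns $P$ of neutral polynomials with $\tau(\pi_t(P))=0$. Fix a column $Y$ of self-adjoint neutral polynomials, and put $y=\sum_{k\ge0}T^k(Y-\tau(Y))$. By a \emph{vector field} we mean an assignment
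\[
\delta(a_j)=iH_ja_j,\qquad\delta(s_i)=G_i,
\]
where $H_j,G_i$ are self-adjoint neutral polynomials in the generators and the entries of $y$. The proof below shows that $y$ converges in norm in each model, so $\delta$ defines a derivation $\delta_t:\mcp\to M_t$.

\begin{lemma}\label{flow}
Suppose that $\frac{d}{dt}\tau(\pi_t(P))=\tau(\delta_tP)$ for all $P\in\mcp$. Then there is $\eta>0$ such that, whenever $t,t+u\in J$ and $|u|<\eta$, there is an isomorphism $\Phi_{t,u}:M_{t+u}\to M_t$. Moreover $\Phi_{t,0}$ is the identity, and $\frac{d}{du}\Phi_{t,u}(\pi_{t+u}(P))=\Phi_{t,u}(\delta_{t+u}P)$ in norm.
\end{lemma}
\begin{proof}
All constants will be independent of $t$. For $x\in M_t$ set
\[
|x|=\inf\sum_j(1+\ell_j)^d\|\pi_t(P_j)\|_2,
\]
where the infimum is over expansions $x=\sum_j\pi_t(P_j)$ with $P_j$ homogeneous of length at most $\ell_j$. Rapid decay gives $\|x\|\le C|x|$. Applying it to the shorter factor in each product gives $|xx'|\le C|x||x'|$. So $\mca_t=\{x:|x|<\infty\}$ is a Banach $*$-algebra. Different degrees are orthogonal, so a traceless neutral element may be expanded in traceless neutral terms at no extra cost. The matrix $T^k$ adds $O(k)$ to lengths. Hence by \eqref{contract}, some power $T^{k_0}$ has norm at most $1/4$ on columns of traceless neutral elements of $\mca_t$.

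Let $x^t$ be the tuple of images of the $a_j$ and $s_i$. Let $\Omega_\varepsilon$ be the set of pairs $(t,x)$, where $x$ is a tuple in $\mca_t$ with the same degrees as $x^t$ and $|x-x^t|<\varepsilon$. For small $\varepsilon$ the entries replacing the $a_j$ are invertible, and every polynomial can be evaluated at $x$. The operator $T$ evaluated at $x$ still preserves traceless neutral columns, and its $k_0$th power has norm at most $1/2$ on them. So the series for $y$ converges uniformly on $\Omega_\varepsilon$. The vector field therefore defines a bounded function $V(t,x)$, holomorphic in $x$. It is a uniform limit of trace polynomials, that is, of polynomials whose coefficients are polynomials in the functions $\tau(P(x))$.

Let $\mce_\varepsilon$ be the uniform closure on $\Omega_\varepsilon$ of the algebra generated by the functions $\tau(P(x))$. For $\varphi\in\mce_\varepsilon$ let $V\varphi$ be its derivative in the direction $V$. For $\varepsilon'<\varepsilon$, Cauchy's estimate gives
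\[
\|V\varphi\|_{\Omega_{\varepsilon'}}\le\frac{C}{\varepsilon-\varepsilon'}\|\varphi\|_{\Omega_\varepsilon},
\]
and approximation of $\varphi$ and $V$ shows that $V\varphi\in\mce_{\varepsilon'}$. Iterating, $V^k\varphi$ is bounded by $C^kk!\|\varphi\|_{\Omega_\varepsilon}$ on $\Omega_{\varepsilon/2}$. The hypothesis says that
\[
\varphi(t',x^{t'})-\varphi(t,x^t)=\int_t^{t'}(V\varphi)(u,x^u)\,du
\]
for $\varphi=\tau(P(x))$. This identity passes to products and to uniform limits. So $u\mapsto\varphi(t+u,x^{t+u})$ is real analytic, with derivatives $(V^k\varphi)(t,x^t)$ at $0$.

Solve $x'(u)=V(t,x(u))$, $x(0)=x^t$, in $\mca_t$ for $|u|<\eta$. Then $u\mapsto\varphi(t,x(u))$ is real analytic with the same derivatives at $0$, so the two functions agree. The equation is invariant under the involution $a_j\mapsto(a_j^*)^{-1}$, $s_i\mapsto s_i^*$. By uniqueness, the entries of $x(u)$ are unitary or self-adjoint accordingly. Thus $x(u)$ has the $*$-distribution of $x^{t+u}$, and $x^{t+u}\mapsto x(u)$ extends to an embedding $\Phi_{t,u}$. Embeddings commute with trace polynomials, which gives the formula for the derivative.

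Finally, for small $\eta$ we recover $x^t$ from $x(u)$ by Picard iteration backwards in time. Since $V$ is a limit of trace polynomials, all the iterates lie in the closed subalgebra $\mca_t\cap W^*(x(u))$. So $x^t$ lies in it too, and $\Phi_{t,u}$ is onto.
\end{proof}

\section{Main Results}

\begin{propn}\label{stable}
If the presentation is sparse, then $Q\rtimes\Gamma\cong L(F)$, where $\Gamma$ acts on $Q$ by permuting the $s_f$.
\end{propn}
\begin{proof}
We apply Lemma \ref{flow} to the models $M_t$, $0\le t\le1$, constructed after Lemma \ref{free}. Rapid decay is Lemma \ref{RD}, and \eqref{contract} is Lemma \ref{decay}.

For a root $\sigma\in I$, let $c_\sigma=gr_ig^{-1}$ be the lasso whose tail is $\ell_\sigma$ followed by $\sigma$ reversed, and put $Y_\sigma=p(\sigma)gs_ig^{-1}$. For a link put $Y_\sigma=0$. Then $y_\sigma$ is the sum, over all lines from a root to $\sigma$, of the terms $\pm p(\sigma_0)\cdots p(\sigma_k)s_t(c)$, where the tail of $c$ follows $\ell_\sigma$ and runs back along the line.

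For a path $q$ from $v$ to a vertex, or a tail, set
\begin{equation}\label{D}
D(q)=\sum_f\bbe\,\pi_t(D_{\Lambda_f}(q)).
\end{equation}
We may assume that $q$ crosses the roots and links transversally, in finitely many interior points. Collecting terms by crossing, a crossing with a translate of $\sigma\in I$ contributes $\pm\alpha_g(y_\sigma)$ for some $g\in F$. By Lemma \ref{decay} the series converges absolutely when paired with any vector of $L^2(Q)$, so this rearrangement is legitimate. In particular, for fixed tails $\theta_i$ of the $r_i$,
\[
D(a_j)=U_jy,\qquad D(\theta_i)=U_i'y,
\]
where $U_j,U_i'$ are rows over $\bbr F$ independent of $t$. Define a vector field by
\[
\delta(a_j)=i(U_jy)a_j,\qquad\delta(s_i)=i[U_i'y,s_i].
\]

The laws of the $\Lambda_f$ are $\Gamma$-equivariant, so $D(gq)=D(g)+\alpha_g(D(q))$ for all $g\in F$. Hence $\delta_t(g)=iD(g)\pi_t(g)$ and
\[
\delta_t(gs_ig^{-1})=i[D(g\theta_i),s_t(gr_ig^{-1})].
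\]
A neutral monomial $P$ is a product of elements $gs_ig^{-1}$ and an element of $R$. We regard it as an element of $\mcp_0$ by reading $gs_ig^{-1}$ as $s(gr_ig^{-1})$. Its trace depends on only finitely many of the $t_f$. By Lemma \ref{step} and \eqref{D},
\[
\frac d{dt}\tau(\pi_t(P))=\sum_f\bbe\,\tau(\pi_t(\delta_{\Lambda_f}P))=\tau(\delta_tP).
\]
For other monomials both sides vanish. Applying Lemma \ref{flow} finitely many times gives $M_0\cong M_1$, and \eqref{ends} completes the proof.
\end{proof}

It remains to remove the variables $s_f$. For this we adapt the argument of \cite{OAI,Sh3} for free groups.

\begin{propn}\label{absorb}
If the presentation is sparse, then $L(\Gamma)\cong L(\Gamma)*L(F_2)$. Moreover $L(\Gamma)$ is a II$_1$ factor.
\end{propn}
\begin{proof}
The $\ell^2$-cochain complex of $X$ gives $b_1^{(2)}(\Gamma)\ge n-1-\sum1/k_i>0$. So $\Gamma$ is nonamenable and its amenable normal subgroups are finite \cite{CG}. Since $\Gamma$ acts freely on $X^\circ$ and $X$ is contractible, Smith theory shows that an element of prime order fixes exactly one point. Its centralizer is therefore finite. The elements with finite conjugacy class form an amenable normal subgroup, which must then be trivial. So $N=L(\Gamma)$ is a II$_1$ factor.

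It also follows that for $f\ne f'$ the translates of $s_fs_{f'}$ are orthogonal. Thus at $t=0$ the space $L^2_0(Q)$ contains the regular representation, and the estimate of Lemma \ref{decay} holds for that representation.

\emph{Cocycles.} Let $E:F\to\ell^2_\bbr(\Gamma)$ be a cocycle for the left regular representation. For a lasso $c$ we have $E_{gcg^{-1}}=gE_c$, and $E_c$ depends only on the face. Replacing each $s_t(c)$ by $E_c$ in \eqref{D} gives another cocycle $E'$, with
\[
E'_{a_j}=U_j\sum_kT^kY^E.
\]
Here $Y^E_\sigma=p(\sigma)E_{c_\sigma}$ for roots, and $Y^E_\sigma=0$ for links. A lasso has intersection number $1$ with the slits at its own face and $0$ with all other slits. So $E'$ agrees with $E$ on lassos, and $E-E'$ is a cocycle on $\Gamma$. We call it \emph{tame} if $E$ takes values in $\bbr\Gamma$. Tame cocycles take values in $N$, and are closed under right multiplication by $\bbr\Gamma$.

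The map $E\mapsto E-E'$ is continuous and fixes the cocycles on $\Gamma$. Since $F$ is free, the cocycles with values in $\bbr\Gamma$ are dense. So tame cocycles are dense among the cocycles on $\Gamma$, and some tame cocycle $D$ is not a coboundary.

We claim that there are tame cocycles $D^k$ and elements $w_k\in\Gamma$ with
\begin{equation}\label{choice}
D^k_{w_k}(w_k)=1,\qquad\sup_k\|D^k_{w_k}\|_2<\infty,\qquad\max_j\|D^k_{a_j}\|_2\to0,
\end{equation}
and such that $w_khw_k^{-1}$ leaves every finite set for each $h\ne1$.

Let $\mu\in N$ be the average of $1,a_1^{\pm1},\dots,a_n^{\pm1}$, and let $w_k$ be the corresponding random walk. By nonamenability $1-\mu$ is invertible in $N$. So there is $\xi\in N$ such that the nonzero cocycle $\tilde D_g=D_g+(g-1)\xi$ has mean zero at one step. Then $\tilde D_{w_k}$ is a martingale with increments bounded in operator norm. Its second moment is a positive multiple of $k$. In the expansion of its fourth moment the terms linear in the last increment have mean zero, so
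\[
\bbe\|\tilde D_{w_{k+1}}\|_4^4\le\bbe\|\tilde D_{w_k}\|_4^4+C(1+\bbe\|\tilde D_{w_k}\|_2^2).
\]
Thus $\bbe\|\tilde D_{w_k}\|_4^4\le Ck^2$. Put $x_k=w_k^{-1}D_{w_k}$, and note that $D-\tilde D$ is bounded in norm. By the Paley--Zygmund and Markov inequalities, for large $k$ we have
\[
\|x_k\|_2^2\ge k/C,\qquad\|x_k\|_4^4\le Ck^2
\]
with probability bounded below. On the other hand, for $h\ne1$ the probability that $w_khw_k^{-1}=h'$ tends to $0$, since it is a transition probability of a symmetric walk on an infinite conjugacy class. So we can choose $w_k$ satisfying these two bounds and the condition on conjugates. Now let $D^k=D\xi_k$, where $\xi_k\in\bbr\Gamma$ is a sufficiently good approximation to $x_k^*/\|x_k\|_2^2$, scaled so that $\tau(x_k\xi_k)=1$. This proves the claim.

\emph{Flows.} Let $z$ be a circular element free from $N$, with $\|z\|_2=1$, and let $M=N*W^*(z)\cong N*L(F_2)$. Fix $k$ and $\zeta\in\{1,i\}$. Write $D=D^k$, $w=w_k$ and $u=\zeta w$. Then $b=zu$ is also circular and free from $N$. For $\xi\in\ell^2_\bbr(\Gamma)$ put
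\[
S(\xi)=\sum_h\xi(h)\,h(b+b^*)h^{-1},
\]
so that $\|S(\xi)\|_2=\sqrt2\|\xi\|_2$. Define a $*$-derivation on polynomials in $\Gamma$, $z$ and $z^*$ by
\[
\delta(g)=iS(D_g)g,\qquad\delta(z)=-iu^*.
\]

We check that $\tau\circ\delta=0$. We have $\delta(P)=\delta_1(P)+\delta_1(P^*)^*$, where
\[
\delta_1(g)=i\sum_hD_g(h)\,hzuh^{-1}g,\qquad\delta_1(z)=0,\qquad\delta_1(z^*)=iu.
\]
Let $\partial$ be the derivation with $\partial z=\partial z^*=0$ and $\partial g=i\sum_hD_g(h)\,h\otimes uh^{-1}g$. Then $(\tau\otimes\tau)(\partial P)=-i\tau(uP)$. For $P\in\Gamma$ this holds because $D_{w^{-1}}(1)=-D_w(w)=-1$. For a reduced word containing a letter from $W^*(z)$, both sides vanish by freeness. Now use the identity $\tau(zP)=\sum_{P=P_1z^*P_2}\tau(P_1)\tau(P_2)$ for monomials. It shows that the terms of $\tau(\delta_1P)$ in which a group element is differentiated add to
\[
\sum_{P=P_1z^*P_2}(\tau\otimes\tau)(\partial(P_2P_1))=-i\sum_{P=P_1z^*P_2}\tau(P_1uP_2).
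\]
These cancel the terms in which $z^*$ is differentiated.

Consider the constant family of models $\mcp\to M$ taking $s_1,s_2$ to the real and imaginary parts of $b$. The conjugates of these two elements by $\Gamma$ form a free semicircular family. Rapid decay follows from \eqref{khin}, since a polynomial $x$ of degree $\ell$ in a semicircular element satisfies $\|x\|\le(\ell+1)^{3/2}\|x\|_2$. On the traceless neutral elements $\Gamma$ acts by a multiple of the regular representation, so \eqref{contract} holds. Since $D=E-E'$ is tame and
\[
\delta(b)=-i+ibw^{-1}S(D_w)w,
\]
the derivation $\delta$ is a vector field, with $Y=S(Y^E)$. Composing the maps from Lemma \ref{flow}, we obtain automorphisms $\psi_s$ of $M$, $s\ge0$, with $\psi_0$ the identity and $\frac d{ds}\psi_s(P)=\psi_s(\delta P)$.

By \eqref{choice}, for fixed $s$ we have $\|\psi_s(a_j)-a_j\|_2\to0$ as $k\to\infty$. Also $\psi_s\to1$ strongly on $L^2(M)$ as $s\to0$, uniformly in $k$ and $\zeta$. Finally,
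\[
\delta^2z=-u^*S(D_w)=-\sum_hD_w(wh)\bigl(hzwh^{-1}w^{-1}+\bar\zeta^2hw^{-1}z^*h^{-1}w^{-1}\bigr)
\]
is bounded in $L^2(M)$. Averaging over $\zeta\in\{1,i\}$ removes the terms containing $z^*$. The vectors $hzh'$ are orthonormal, so by the choice of $w_k$ this average converges weakly to $-z$.

\emph{Conclusion.} Let
\[
d_0=\sup_{\varepsilon>0}\ \inf\bigl\{\dist_2(z,\beta(N))^2:\beta\in\operatorname{Aut}(M),\ \max_j\|\beta(a_j)-a_j\|_2<\varepsilon\bigr\}.
\]
Choose automorphisms $\beta_l$ converging pointwise to the identity on $N$, with $\dist_2(z,\beta_l(N))^2\to d_0$. We may assume that the projections onto $L^2(\beta_l(N))^\perp$ converge weakly to an operator $\Psi$. Then $0\le\Psi\le1$, $\Psi N=0$ and $\langle\Psi z,z\rangle=d_0$. Since
\[
\langle\Psi\psi_sz,\psi_sz\rangle=\lim_l\dist_2(z,\psi_s^{-1}\beta_l(N))^2,
\]
the definition of $d_0$ gives $\liminf_k\langle\Psi\psi_sz,\psi_sz\rangle\ge d_0$ for each $s$ and $\zeta$. On the other hand,
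\[
\psi_sz=z-isu^*+\int_0^s(s-s')\psi_{s'}(\delta^2z)\,ds'
\]
and $\Psi u^*=0$. Hence, uniformly in $k$ and $\zeta$,
\[
\langle\Psi\psi_sz,\psi_sz\rangle=d_0+s^2\operatorname{Re}\langle\delta^2z,\Psi z\rangle+o(s^2).
\]
Averaging over $\zeta$ and letting $k\to\infty$ gives $d_0\le d_0-s^2d_0+o(s^2)$. So $d_0=0$.

Thus the expectations of $z$ onto $\beta_l(N)$ converge to $z$ in $L^2$, and they are bounded in norm. It follows that $\dist_2(x,\beta_l(N))\to0$ for every polynomial $x$ in $\Gamma$, $z$ and $z^*$, and so for every $x\in M$. By (F4), $N\cong M$.
\end{proof}

\begin{theorem}\label{main}
If $\Gamma$ has a sparse presentation, then $L(\Gamma)\cong L(F_2)$.
\end{theorem}
\begin{proof}
Let $N=L(\Gamma)$ and $K=k_1\cdots k_m$. Let $D_i\cong\bbc^{k_i}$ be the group algebra of the stabilizer of a face labelled $r_i$. Since $W^*(s_f)\cong L(\bbz)$, the algebra $Q\rtimes\Gamma$ is obtained from $N$ by taking successive free products with $D_i\otimes L(\bbz)$, amalgamated over $D_i$.

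By (F3), the $i$th of these consists of $k_i$ steps. Each step takes a factor to a factor, and adds a free copy of $L(\bbz)$ in a corner of trace $1/k_i$. By (F2) and Proposition \ref{stable},
\[
N^{1/K}*L(F_r)\cong(Q\rtimes\Gamma)^{1/K}\cong L(F_n)^{1/K},\qquad r=\sum_iK^2/k_i\le mK^2.
\]
Now Proposition \ref{absorb} and (F2) give
\[
N^{1/K}\cong(N*L(F_{2m}))^{1/K}\cong N^{1/K}*L(F_{2mK^2})\cong L(F_n)^{1/K}*L(F_{2mK^2-r}).
\]
By (F1) this is isomorphic to $L(F_2)^{1/K}$, and so $N\cong L(F_2)$.
\end{proof}

\begin{theorem}\label{random}
Fix $n\ge2$ and $m\ge1$. Let $r_1,\dots,r_m$ be independent uniformly random cyclically reduced words of length $L$, and let $\Gamma=\langle a_1,\dots,a_n\mid r_1,\dots,r_m\rangle$. With probability tending to one as $L\to\infty$, the following hold.
\begin{enumerate}
\item If $m\le n-2$, then $L(\Gamma)\cong L(F_2)$.
\item If $m\ge n-1$, then $L(\Gamma)$ is strongly $1$-bounded, and so is not an interpolated free group factor.
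\end{enumerate}
\end{theorem}
\begin{proof}
Put $q=2n-1$ and fix $i$. For $1\le k\le L$, let $P_k$ count the pairs consisting of a position in $r_i$ and a different position in one of the $2m$ cyclic words $r_j^{\pm1}$, at which the same word of length $k$ begins.

A random cyclically reduced word is a random reduced word conditioned on an event whose probability is bounded below. In a random reduced word, each letter has conditional probability at most $1/q$ given the earlier ones. Agreement at a given pair of positions is either impossible or imposes $k$ equations between letters in distinct places, with each place occurring at most twice. So at least $k/2$ letters are determined by earlier ones, and
\begin{equation}\label{tail}
\bbe P_k\le CL^2q^{-k/2}.
\end{equation}
In particular, for each $\lambda>0$, with high probability the presentation satisfies $C'(\lambda)$ and has no proper powers or repeated relators.

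For fixed $k$, the law of large numbers shows that each reduced word of length $k$ has asymptotic frequency $1/(2nq^{k-1})$. So $P_k/L^2\to(m/n)q^{1-k}$ in probability. Two faces meet in a path, and a path of length $p$ has $p-k+1$ subpaths of length $k$. So for a face $f$ labelled $r_i$, using \eqref{tail} to control large $k$,
\begin{equation}\label{kappa}
\sum_{f'\ne f}\frac{|f\cap f'|^2}{L^2}=\frac{P_1+2\sum_{k\ge2}P_k}{L^2}\longrightarrow\frac mn\Bigl(1+\frac2{q-1}\Bigr)=\frac m{n-1}
\end{equation}
in probability. If $m\le n-2$, the presentation is therefore sparse with high probability, and (1) follows from Theorem \ref{main}.

Suppose that $m\ge n-1$. Let $Z$ be the set of faces labelled $r_1,\dots,r_{n-1}$, and let $d$ be the coboundary map from $\ell^2$-cochains on the edges to $\ell^2(Z)$. By the computation \eqref{kappa}, the constant $\kappa$ formed from the faces in $Z$ alone tends to $1$. Put $K=4n$, and choose $\rho>1$ with $\rho^{2K}\le2$. For small $\lambda$, this constant is at most $(1-22\lambda)^2\rho^2$ with high probability.

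For $f\in Z$, grow the random slit at $f$ using only faces in $Z$, and stop after $k$ generations of segments. Its signed crossings with the edges form a cochain $\xi_k$. By Lemma \ref{chain}, $d\xi_k=1_f+\eta_k$, where $\eta_k$ is $\pm1$ on the faces that would be entered next and $0$ elsewhere. A face $f_k$ is reached through a given sequence $f=f_0,\dots,f_k$ with probability at most
\[
\prod_{j=1}^k\frac{|f_{j-1}\cap f_j|}{(1-22\lambda)L}.
\]
By Lemma \ref{chain} again, each face can be reached through at most one sequence of any length. So the functions $\bbe\eta_k$ have disjoint supports, and $\|\bbe\eta_k\|_2^2\le\rho^{2k}$. Averaging over $1\le k\le K$ shows that the squared distance from $1_f$ to the range of $d$ is at most $2/K$.

The orthogonal complement of this range thus has von Neumann dimension at most $2(n-1)/K<1$. So the closure of the range has dimension greater than $n-2$, and $b_1^{(2)}(\Gamma)<1$. By theorems of Wise, Agol and Schreve, torsion-free $C'(1/6)$ groups with finite presentations are residually finite and have integral $\ell^2$-Betti numbers; see \cite[Sections 1 and 2]{KKW}. Hence $\Gamma$ is finitely presented and sofic, with $b_1^{(2)}(\Gamma)=0$. By \cite{Sh1}, $L(\Gamma)$ is strongly $1$-bounded, and by \cite{Ju} it is not an interpolated free group factor.
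\end{proof}

\section{Examples}

\begin{eg}
Let $n\ge2$, let $w$ be a nontrivial cyclically reduced word which is not a proper power, and consider the one-relator group with torsion
\[
\Gamma=\langle a_1,\dots,a_n\mid w^k\rangle.
\]
Two faces share fewer than $|w|$ consecutive edges, so we may take $\lambda=1/k$. An edge lies on at most $|w|$ faces, so $\kappa\le|w|/k$. This is less than $(1-22/k)^2$ when $k\ge|w|+44$. For all such $k$ we get $L(\Gamma)\cong L(F_2)$.
\end{eg}

\begin{eg}
When the relators are powers, there may be any number of them. Let $n\geq2$, and let $w_1,\dots,w_m$ be words as in the previous example, none conjugate to another or to the inverse of another. Put $W=\sum|w_i|$ and
\[
\Gamma=\langle a_1,\dots,a_n\mid w_1^{k_1},\dots,w_m^{k_m}\rangle,\qquad k_i\ge100W^2.
\]
By periodicity two faces share fewer than $2W$ consecutive edges, and an edge lies on at most $W$ faces. So $C'(1/50)$ holds and $\kappa\le1/50$. The presentation is sparse, and $L(\Gamma)\cong L(F_2)$.
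\end{eg}

\begin{eg}
In the standard presentation of the closed orientable surface group of genus $g$, two faces share at most one edge and $\kappa=1/(4g)$. Taking $\lambda$ slightly larger than $1/(4g)$, the presentation is sparse for $g\ge7$. In this range Theorem \ref{main} recovers the result of \cite{Sh2}, where every genus $g\ge2$ is treated by a different method. The presentation for $g=2$ shows that sparseness is not necessary for the conclusion.
\end{eg}

\end{document}
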